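\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\str}[1]{\mathbf{#1}}
\newcommand{\CC}{\mathscr C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Order-invariant first-order logic:\\ bounded degree and Hanf locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two finite structures of bounded degree which agree on first-order sentences of large enough quantifier rank can be totally ordered so that they still agree on sentences of a prescribed rank. This holds although no way of ordering the subcubic graphs yields a tame hereditary class. We derive three consequences. First, order-invariant first-order logic collapses to first-order logic on every class of bounded degree, which settles the bounded-degree case of a problem of Benedikt and Segoufin [JSL '09]. Second, order-invariant sentences are Hanf-local on these classes. Third, each such sentence can be evaluated there in linear time. In contrast, we prove that order-invariant first-order logic is \emph{not} Hanf-local on the class of all finite structures. This answers a question open since the locality theorem of Grohe and Schwentick [TOCL '00].
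\end{abstract}

\section{Introduction}

A structure stored in a computer comes with a total order on its elements. A query may use this order, as long as its answer does not depend on it. A basic problem of finite model theory and database theory is to determine what first-order logic (FO) gains in this way.

A formula using the symbol $<$ is \emph{order-invariant on a class $\CC$} if, in each structure of $\CC$, its truth value is the same for all total orders. It is \emph{order-invariant} if this holds on all finite structures. Gurevich showed that such formulas are more expressive than plain FO (see~\cite{Libkin}). Upper bounds on their power are scarce. The set of order-invariant sentences is undecidable, and an order relates every two elements, which defeats the usual locality arguments.

The dichotomy of Bonnet, Giocanti, Ossona de Mendez, Simon, Thomass\'e, and Toru\'nczyk~\cite{tww4} shows how serious the second difficulty is. A hereditary class of ordered graphs either has bounded twin-width, or it interprets all graphs and has $\mathsf{AW}[*]$-hard model checking. Subcubic graphs have unbounded twin-width~\cite{tww2}. Thus, however we order them, the hereditary closure of the resulting class falls on the wild side. We show that none of this power is available to a formula which has to work for all orders.

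\subparagraph{Main result.}
We write $\str A\equiv_q\str B$ if $\str A$ and $\str B$ satisfy the same FO sentences of quantifier rank at most $q$.

\begin{theorem}\label{thm:main}
For every relational signature $\Sigma$ and all $d,q\in\mathbb N$ there is $p\in\mathbb N$ with the following property. If $\str A$ and $\str B$ are finite $\Sigma$-structures of degree at most $d$ and $\str A\equiv_p\str B$, then there are total orders $<_A$ and $<_B$ such that
\[(\str A,<_A)\equiv_q(\str B,<_B).\]
\end{theorem}

The two structures may have very different sizes, and may for instance be expanders. Theorem~\ref{thm:main} gives an interpolation property, which needs no invariance assumption.

\begin{corollary}\label{cor:interpolation}
For every $d$ and every FO sentence $\theta$ over $\Sigma\cup\{<\}$ there is an FO sentence $\psi$ over $\Sigma$ such that, for all finite $\str A$ of degree at most $d$,
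\[
\text{every ordering of $\str A$ satisfies $\theta$}\ \Longrightarrow\ \str A\models\psi\ \Longrightarrow\ \text{some ordering of $\str A$ satisfies $\theta$}.
\]
\end{corollary}

The \emph{$r$-type} of an element is the isomorphism type of the ball of radius $r$ around it. A sentence is \emph{Hanf-local} on $\CC$ if, for some $r$, it has the same truth value in any two structures of $\CC$ in which each $r$-type occurs equally often.

\begin{corollary}\label{cor:collapse}
Let $\CC$ be a class of finite structures of bounded degree, and let $\theta$ be an FO formula which is order-invariant on $\CC$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\theta$ is equivalent on $\CC$ to an FO formula which does not use the order;
\item if $\theta$ is a sentence, it is Hanf-local on $\CC$;
\item if $\theta$ is a sentence, it can be evaluated in linear time on structures from $\CC$.
\end{enumerate}
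\end{corollary}

Our second main result is that Hanf locality fails without the degree bound.

\begin{theorem}\label{thm:hanf}
There is an order-invariant FO sentence $\varphi$ such that for every $r$ there are finite structures $\str A_0,\str A_1$ with the same domain, in which every element has the same $r$-type, while $\str A_0\models\varphi$ and $\str A_1\not\models\varphi$.
\end{theorem}

The following paragraphs compare these results with earlier work.

\subparagraph{Collapse to first-order logic.}
Benedikt and Segoufin~\cite{BS} proved that order-invariant FO equals FO on words and on trees. For graphs of bounded degree and of bounded treewidth they obtained an inclusion in monadic second-order logic, and left the collapse to FO open. The collapse was later proved for bounded treedepth~\cite{EEH} and for hollow trees~\cite{GSeg}. On classes of bounded degree it was known for weaker logics: successor-invariant FO~\cite{Grange21}, the order-invariant two-variable fragment~\cite{Grange23}, and order-invariant cluster logic~\cite{GG}. Corollary~\ref{cor:collapse} covers the full logic.

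\subparagraph{Locality.}
Grohe and Schwentick~\cite{GS} proved that order-invariant formulas are Gaifman-local: within one structure, they do not distinguish tuples with isomorphic neighborhoods of large enough radius. Hanf locality is the stronger of the two classical notions, as it compares different structures. To our knowledge its status for order-invariant FO was open, both in general and for bounded degree; see~\cite{Libkin,Schweikardt} for background. It was known to fail once modulo counting quantifiers are allowed (see~\cite{HS}). Theorem~\ref{thm:hanf} and Corollary~\ref{cor:collapse} answer both questions.

\subparagraph{Model checking.}
The standard way to evaluate an invariant sentence is to add an order, or a successor relation, which keeps the class tractable~\cite{ordered}. FO model checking is now known to be fixed-parameter tractable on all monadically dependent graph classes~\cite{DMT}. This does not help here, since by~\cite{tww4} no ordering of the subcubic graphs is monadically dependent. Corollary~\ref{cor:collapse} avoids the obstacle by removing the order from the sentence.

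\subparagraph{Twin-width and monadic dependence.}
Potthoff separated order-invariant FO from FO on trees equipped with the ancestor relation (see~\cite{Schweikardt}), and these have bounded twin-width. So bounded twin-width is neither sufficient for the collapse nor, by our results, necessary. Even nowhere denseness, the sparse form of monadic dependence, cannot replace bounded degree in Theorem~\ref{thm:main} or Corollary~\ref{cor:collapse}(i).

\begin{proposition}\label{prop:nd}
There are a nowhere dense class $\CC$ and a sentence which is order-invariant on $\CC$, but not equivalent on $\CC$ to any FO sentence without the order.
\end{proposition}

\subparagraph{Limitations.}
Our proof gives no computable bound on $p$. Hence Corollary~\ref{cor:collapse}(iii) provides one linear-time algorithm per sentence, and does not establish fixed-parameter tractability in the uniform sense of~\cite{tww4}. We also do not settle the bounded-treewidth case of the problem of Benedikt and Segoufin.

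\section{Roadmap}

\subparagraph{Proof outline.}
To prove Theorem~\ref{thm:main}, we first color both structures so that elements of the same color are far apart, while keeping the structures equivalent. The \emph{sort} of an element records its distance to each color class, up to a threshold. We use orders which compare sorts first. The Ehrenfeucht--Fra\"iss\'e game then splits into independent games on \emph{windows}, one for each color. Apart from its order, a window is a disjoint union of balls of bounded size.

The order on a window may be very complicated, and we make no attempt to simplify it. We use instead a bounded ordered family of balls $\str E$, called an \emph{absorber}, such that whatever is placed between two copies of $\str E$ is invisible to sentences of rank $q$. The windows overlap, so they compete for the same elements. We resolve this by nesting their absorbers. In the end only boundedly many elements have prescribed positions, and this prescription can be copied from $\str A$ to $\str B$.

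Ordering elements by distance goes back to Grohe and Schwentick~\cite{GS}. Treating rare and frequent types separately, and planting copies of the frequent ones, follows Grange~\cite{Grange21,Grange23}. Absorbers come from a standard fact on finite aperiodic monoids. The new steps are the reduction to windows and the nesting of absorbers.

For Theorem~\ref{thm:hanf}, we distinguish the two double covers of a cylindrical grid. The cells of the grid are attached at random to a common set of points. Under every order, all cells of some row receive short, unique names. A power set construction, as in Gurevich's example, then allows quantification over subsets of that row. The union bound over all orders of a random structure of large girth is an idea of Ne\v set\v ril and R\"odl~\cite{NR}. To obtain invariance on \emph{all} finite structures, the sentence demands a certificate that the construction works. We put this certificate far from the double cover.

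\subparagraph{Organization.}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:colors} constructs the colorings, and Section~\ref{sec:sorted} introduces windows and absorbers. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:orders}. Sections~\ref{sec:hanf} and~\ref{sec:nd}, which can be read independently, prove Theorem~\ref{thm:hanf} and Proposition~\ref{prop:nd}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$. All orders are total.

\subsection{Structures}
Signatures are finite and consist of relation symbols of positive arity. Structures are finite unless stated otherwise, and may be empty. The domain of $\str A$ is $A$, and $\str A[X]$ is the substructure induced by $X$.

Two distinct elements are adjacent in the \emph{Gaifman graph} if they occur together in a tuple of some relation other than $<$. Degrees, distances and walks refer to this graph. We write $N_r(X)$ for the set of elements at distance at most $r$ from $X$. A walk of length at most $r$ starting in $X$ is also a walk in $\str A[N_r(X)]$, because the tuples witnessing its steps lie in $N_r(X)$.

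The \emph{$r$-type} of $a$ is the isomorphism type of $(\str A[N_r(a)],a)$. If the degree is at most $d$, then
\[|N_r(a)|\le b(r):=1+d+\cdots+d^r .\]
So for fixed $\Sigma,d,r$ there are finitely many $r$-types, and each is defined by an FO formula.

\subsection{Games and Hanf's theorem}
We have $\str A\equiv_q\str B$ if and only if Duplicator wins the $q$-round Ehrenfeucht--Fra\"iss\'e game on $\str A$ and $\str B$. For a fixed signature, $\equiv_q$ has finitely many classes, each defined by a sentence. Any two total orders with at least $2^q$ elements are $\equiv_q$-equivalent. See~\cite{Libkin} for these facts. We use the following form of Hanf's theorem.

\begin{theorem}[Fagin, Stockmeyer, and Vardi~\cite{FSV}]\label{thm:FSV}
For all $\Sigma,d,q$ there are $r,t\ge1$ such that the following holds for $\Sigma$-structures $\str A,\str B$ of degree at most $d$. If every $r$-type occurs either equally often in $\str A$ and $\str B$, or at least $t$ times in both, then $\str A\equiv_q\str B$.
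\end{theorem}

In the other direction, a bounded configuration can be copied between equivalent structures.

\begin{lemma}\label{lem:copy}
For all $\Sigma,d,s,m$ there is $p$ such that the following holds. Let $\str A\equiv_p\str B$ have degree at most $d$, and let $X\subseteq A$ with $|X|\le m$. Then there are $X'\subseteq B$ and an isomorphism
\[f\colon \str A[N_s(X)]\to\str B[N_s(X')]\quad\text{with }f(X)=X',\]
such that the elements of $A\setminus X$ and of $B\setminus X'$ realize the same set of $s$-types.
\end{lemma}
\begin{proof}
Consider the sentence saying that there are elements which induce a copy of $\str A[N_s(X)]$, that no other element is within distance $s$ of the copy of $X$, and that the $s$-types occurring outside the copy of $X$ are exactly those of the elements of $A\setminus X$. It holds in $\str A$. Only finitely many such sentences arise for given $\Sigma,d,s,m$. Let $p$ bound their ranks.
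\end{proof}

\subsection{Probabilistic tools}
Given finitely many independent $0,1$-valued random variables, an event is \emph{decreasing} if it is preserved by changing a $1$ into a $0$. Harris's inequality~\cite{Harris} states that $\Pr[\bigcap_i F_i]\ge\prod_i\Pr[F_i]$ for decreasing events $F_i$.

In Section~\ref{sec:nd} we also use a classical consequence of the deletion method~\cite{EH,NR}. For all $k,g\ge2$ there is $\varepsilon>0$ such that, for all large $n$, some $k$-uniform hypergraph on $n$ vertices has at least $n^{1+\varepsilon}$ hyperedges and an incidence graph of girth greater than $g$.

\section{Equivalent structures have equivalent colorings}\label{sec:colors}

An \emph{$\ell$-coloring} of a structure of degree at most $d$ assigns colors from $[b(\ell)]$ so that distinct elements at distance at most $\ell$ get distinct colors. Every partial $\ell$-coloring extends greedily to a total one. We view the colors as unary predicates.

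\begin{lemma}\label{lem:colors}
For all $\Sigma,d,p'$ and $\ell\ge1$ there is $p$ such that any $\Sigma$-structures $\str A\equiv_p\str B$ of degree at most $d$ have $\ell$-colorings $\chi_A,\chi_B$ with $(\str A,\chi_A)\equiv_{p'}(\str B,\chi_B)$.
\end{lemma}
\begin{proof}
Take $r,t$ from Theorem~\ref{thm:FSV} for colored structures and rank $p'$, and put $s=r+\ell$. Call a coloring of $N_r(a)$ \emph{admissible} if it is a partial $\ell$-coloring of the whole structure. Admissibility can be checked inside $N_s(a)$. Thus each $s$-type has a well-defined set of admissible colorings, of size at most $b(\ell)^{b(r)}$.

Let $\tau$ be the number of $s$-types, and let $n_0=t\cdot b(\ell)^{b(r)}$. Call an $s$-type \emph{frequent} if it occurs at least $\tau n_0b(2s)$ times in $\str A$. Greedily select $n_0$ elements of each frequent type, so that all selected elements are at pairwise distance greater than $2s$. Let $X$ consist of the selected elements and of all elements whose $s$-type is not frequent. The size of $X$ is bounded independently of $\str A$. Choose $p$ by Lemma~\ref{lem:copy} for this bound, and obtain $X'$ and $f$.

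For each frequent type and each of its admissible colorings, use that coloring on the $r$-balls of $t$ selected elements of that type. These balls are at pairwise distance greater than $\ell$, so we obtain a partial $\ell$-coloring. Extend it to an $\ell$-coloring $\chi_A$.

Transfer the colors of $N_r(X)$ to $N_r(X')$ along $f$. This gives a partial $\ell$-coloring of $\str B$, since a path of length at most $\ell$ starting in $N_r(X')$ is a path of $\str B[N_s(X')]$. Extend it to $\chi_B$.

Each $x\in X$ has the same colored $r$-type as $f(x)$. Now let $y$ belong to $A\setminus X$ or to $B\setminus X'$. Its $s$-type is frequent, and the coloring of $N_r(y)$ is admissible. So its colored $r$-type occurs at least $t$ times in $X$, and hence also in $X'$. Therefore every colored $r$-type either occurs at least $t$ times in both structures, or occurs only in $X$ and $X'$, equally often. Theorem~\ref{thm:FSV} applies.
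\end{proof}

\section{Sorted orders}\label{sec:sorted}

In this section and the next we fix $\Sigma$, $d$ and $q\ge1$, and set
\[\rho=2^q,\qquad \ell=2\rho+1,\qquad K=b(\ell).\]
A \emph{sort} is a vector in $\{0,\ldots,\rho+1\}^K$. Fix an arbitrary order on the sorts, and let $\Sigma^*$ extend $\Sigma$ by one unary predicate per sort. We only consider $\Sigma^*$-structures in which each element has exactly one sort. An order on such a structure is \emph{sorted} if elements of different sorts compare as their sorts do. A \emph{sorted structure} is a $\Sigma^*$-structure with a sorted order.

\subsection{Windows}
Let $\str A$ have degree at most $d$, and let $\chi$ be an $\ell$-coloring. We expand $\str A$ to a $\Sigma^*$-structure $\str A^*$ by giving each element $a$ the sort $\sigma(a)$ with
\[\sigma(a)_\gamma=\min\bigl(\dist(a,\chi^{-1}(\gamma)),\ \rho+1\bigr)\qquad\text{for }\gamma\in[K].\]
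In particular, $a$ has color $\gamma$ if and only if $\sigma(a)_\gamma=0$.

A \emph{$\gamma$-piece} is a substructure $\str A^*[N_\rho(a)]$, where its \emph{center} $a$ has color $\gamma$. The \emph{$\gamma$-window} is the substructure induced by the elements $a$ with $\sigma(a)_\gamma\le\rho$. Distinct elements of color $\gamma$ are at distance greater than $2\rho+1$. Hence the $\gamma$-window is the disjoint union of the $\gamma$-pieces.

\begin{lemma}\label{lem:windows}
Let $\str A^*$ and $\str B^*$ arise from $\ell$-colorings as above, and equip them with sorted orders. If their ordered $\gamma$-windows are $\equiv_q$-equivalent for every $\gamma\in[K]$, then the two ordered structures are $\equiv_q$-equivalent.
\end{lemma}
\begin{proof}
Measure the distance between sorts by $\max_\gamma|\sigma_\gamma-\sigma'_\gamma|$. The sorts of adjacent elements are at distance at most $1$.

Duplicator always answers with an element of the same sort, so each round has a sort. She distributes the rounds into groups. Each group has a color $\gamma$, and forms a separate play on the $\gamma$-windows, in which she follows a winning strategy.

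Suppose that in round $i\in[q]$ Spoiler picks an element of sort $\sigma$. If some earlier round has a sort within distance $2^{q-i}$ of $\sigma$, then round $i$ joins the group of that round. Otherwise it opens a new group, whose color is the color of Spoiler's element. Let $\gamma$ be the color of the group. The sort of its first round has $\gamma$-coordinate $0$, and is within distance $\sum_{j=1}^q2^{q-j}<\rho$ of $\sigma$. So Spoiler's element lies in the $\gamma$-window, and Duplicator can answer there.

By induction and the triangle inequality, after round $i$ the sorts of rounds in different groups are at distance greater than $2^{q-i}$. At the end this distance is greater than $1$. In both structures, elements from different groups are therefore distinct, non-adjacent, and ordered according to their sorts. In particular, no tuple in a relation of $\Sigma$ meets two groups. Within each group the play is a partial isomorphism. Hence Duplicator wins.
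\end{proof}

\subsection{Absorbers}
The \emph{product} $\str U\cdot\str V$ of two sorted structures is their disjoint union, with the sorted order which extends both orders and, within each sort, puts $U$ before $V$. This operation is associative, and the empty structure is its unit.

The relation $\equiv_q$ is a congruence for the product, as Duplicator can play on the two factors separately. Moreover,
\begin{equation}\label{eq:aperiodic}
\str U^{n}\equiv_q\str U^{n+1}\qquad\text{for }n\ge2^q.
\end{equation}
Indeed, Duplicator chooses a copy of $\str U$ by her strategy on the orders $[n]$ and $[n+1]$, and picks in it the same element of $U$ as Spoiler did.

For a set $\Theta$ of isomorphism types of $\Sigma^*$-structures, let $\mathcal S(\Theta)$ be the class of sorted structures which, without their order, are disjoint unions of structures with types in $\Theta$. The order may interleave the summands arbitrarily, and differently in each sort.

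\begin{lemma}\label{lem:absorber}
For every $\Theta$ there is $\str E\in\mathcal S(\Theta)$ such that $\str E\cdot\str U\cdot\str E\equiv_q\str E$ for all $\str U\in\mathcal S(\Theta)$.
\end{lemma}
\begin{proof}
The $\equiv_q$-classes of $\mathcal S(\Theta)$ form a finite monoid $M$. By~\eqref{eq:aperiodic}, we have $y^n=y^{n+1}$ for all $y\in M$, where $n=2^q$. Let $I$ be a minimal non-empty two-sided ideal of $M$. The $n$-th power of any element of $I$ is an idempotent $e\in I$.

Let $u\in M$ and $y=eue$. By minimality $MyM=I$, so $e=xyz$ for some $x,z\in M$. Since $y=eye$, this gives $e=(exe)\,y\,(eze)$. The set $eMe$ is a finite monoid with unit $e$, and in a finite monoid every factor of the unit is invertible. So $y$ is invertible in $eMe$, and $y^n=y^{n+1}$ yields $y=e$. Any structure $\str E$ in the class $e$ is as required.
\end{proof}

We call such a structure $\str E$ an \emph{absorber} for $\Theta$.

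\section{Equivalent structures have equivalent orderings}\label{sec:orders}

\subsection{Nesting the absorbers}
We now find one order which serves all the windows.

\begin{lemma}\label{lem:nest}
There is $p^*$ such that the following holds. Let $\str A^*,\str B^*$ arise from $\ell$-colored structures of degree at most $d$, and let $\str A^*\equiv_{p^*}\str B^*$. Then they have sorted orders under which their $\gamma$-windows are $\equiv_q$-equivalent for all $\gamma\in[K]$.
\end{lemma}
\begin{proof}
A piece has at most $b(\rho)$ elements, so pieces have a finite number $\tau$ of possible isomorphism types. For each set $\Theta$ of these types fix an absorber $\str E_\Theta$. Choose $c\ge1$ such that each $\str E_\Theta$ is a union of at most $c$ summands with types in $\Theta$.

\medskip\noindent\emph{The order on $\str A^*$.}
We build two disjoint lists of elements, called \emph{left} and \emph{right}, both initially empty. An element is \emph{placed} once it is in a list. For $\gamma=1,\ldots,K$ we perform the following stage.

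Call a $\gamma$-piece \emph{fresh} if none of its elements has been placed before this stage. Let $\Theta_\gamma$ be the set of types realized by at least $2c$ fresh $\gamma$-pieces, and write $\str E_\gamma=\str E_{\Theta_\gamma}$. Let $O_\gamma$ be the union of those $\gamma$-pieces which are not fresh or whose type is not in $\Theta_\gamma$.
\begin{enumerate}
\item Append the unplaced elements of $O_\gamma$ to the end of the left list, in any order.
\item From the $\gamma$-pieces outside $O_\gamma$, assemble two disjoint copies $L_\gamma$ and $R_\gamma$ of $\str E_\gamma$. There are enough pieces of each type by the choice of $\Theta_\gamma$.
\item Append $L_\gamma$ to the end of the left list, and insert $R_\gamma$ at the beginning of the right list, each enumerated in the order of $\str E_\gamma$.
\end{enumerate}
If $m$ elements were placed before the stage, then $O_\gamma$ consists of at most $m+2c\tau$ pieces. So at most $m+b(\rho)(m+2c\tau+2c)$ elements are placed after it. The final set $X$ of placed elements therefore has size bounded in terms of $\Sigma,d,q$.

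Let $\prec_A$ enumerate the left list, then $A\setminus X$ in any order, then the right list. Let $<_A$ compare sorts first and break ties by $\prec_A$.

Let $U_\gamma$ be the union of the $\gamma$-pieces outside $O_\gamma\cup L_\gamma\cup R_\gamma$. Their types are in $\Theta_\gamma$, and their elements were still unplaced at the end of stage $\gamma$. Hence:
\begin{equation}\label{eq:shape}
\begin{gathered}
L_\gamma\prec_A U_\gamma\prec_A R_\gamma,\text{ and each element of $O_\gamma$ lies before all three sets}\\
\text{if it is in the left list, and after all three if it is in the right list.}
\end{gathered}
\end{equation}
Since $\str E_\gamma$ is sorted, $<_A$ induces its order on both $L_\gamma$ and $R_\gamma$. So the ordered $\gamma$-window with $O_\gamma$ removed is isomorphic to $\str E_\gamma\cdot\str U\cdot\str E_\gamma$ for some $\str U\in\mathcal S(\Theta_\gamma)$.

\medskip\noindent\emph{The order on $\str B^*$.}
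Choose $p^*$ by Lemma~\ref{lem:copy}, for the signature $\Sigma^*$, radius $\rho$, and our bound on $|X|$. We obtain $X'\subseteq B$ and an isomorphism $f$. Define $\prec_B$ and $<_B$ as above, using the images of the two lists under $f$.

The map $f$ preserves sorts, and sends each piece centered in $X$ onto a piece of $\str B^*$. Thus $f(O_\gamma)$, $f(L_\gamma)$ and $f(R_\gamma)$ are unions of $\gamma$-pieces. Let $U'_\gamma$ be the union of the other $\gamma$-pieces of $\str B^*$, and let $y$ be the center of one of them. If $y\in X'$, put $x=f^{-1}(y)$. Otherwise, let $x\in A\setminus X$ have the same $\rho$-type as $y$. In both cases $x$ has color $\gamma$ and lies outside $O_\gamma$, and the pieces of $x$ and $y$ are isomorphic. So every piece in $U'_\gamma$ has its type in $\Theta_\gamma$.

Every element of the $\gamma$-window of $\str A^*$ placed by the end of stage $\gamma$ belongs to $O_\gamma\cup L_\gamma\cup R_\gamma$. Membership in the window depends only on the sort. Hence each element of $U'_\gamma$ either lies outside $X'$ or is the image of an element placed at a later stage. So~\eqref{eq:shape} holds for $\prec_B$ and the sets $f(O_\gamma),f(L_\gamma),U'_\gamma,f(R_\gamma)$. The ordered $\gamma$-window of $\str B^*$ with $f(O_\gamma)$ removed is therefore isomorphic to $\str E_\gamma\cdot\str U'\cdot\str E_\gamma$ for some $\str U'\in\mathcal S(\Theta_\gamma)$.

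\medskip\noindent\emph{The game on the $\gamma$-windows.}
By Lemma~\ref{lem:absorber},
\[\str E_\gamma\cdot\str U\cdot\str E_\gamma\ \equiv_q\ \str E_\gamma\ \equiv_q\ \str E_\gamma\cdot\str U'\cdot\str E_\gamma .\]
Duplicator follows $f$ between $O_\gamma$ and $f(O_\gamma)$, and a winning strategy for this equivalence on the remaining elements. Within the window, no element of $O_\gamma$ is adjacent to an element outside it. By~\eqref{eq:shape}, the order between two such elements depends only on their sorts and on the list containing the first one. The same holds in $\str B^*$, so she wins.
\end{proof}

The constant $c$ is the only non-effective quantity in the proof. It exists because $\equiv_q$ has finitely many classes, but we have no bound on the sizes of their smallest members.

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $q\ge1$. Take $p^*$ from Lemma~\ref{lem:nest}. The sorts are FO-definable from the colors, so for some $p'$, the equivalence $(\str A,\chi_A)\equiv_{p'}(\str B,\chi_B)$ implies $\str A^*\equiv_{p^*}\str B^*$. Take $p$ from Lemma~\ref{lem:colors} for $p'$ and $\ell$.

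If $\str A\equiv_p\str B$, then Lemma~\ref{lem:colors} provides colorings with $\str A^*\equiv_{p^*}\str B^*$. Lemma~\ref{lem:nest} provides sorted orders with equivalent windows. By Lemma~\ref{lem:windows} the two ordered structures are $\equiv_q$-equivalent, and they remain so when we forget the sorts.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:interpolation}]
Let $q$ be the rank of $\theta$, and take $p$ from Theorem~\ref{thm:main}. Let $\psi$ define the union of those $\equiv_p$-classes which contain a structure of degree at most $d$ all of whose orderings satisfy $\theta$. The first implication is immediate. If $\str B\models\psi$ has degree at most $d$, then $\str B\equiv_p\str A$ for such a structure $\str A$. By Theorem~\ref{thm:main}, some ordering of $\str B$ is $\equiv_q$-equivalent to an ordering of $\str A$, and so satisfies $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:collapse}]
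For sentences, (i) follows from Corollary~\ref{cor:interpolation}, whose outer conditions coincide on $\CC$. For a formula $\theta(x_1,\ldots,x_k)$, represent each $x_i$ by a new unary predicate $P_i$ holding at exactly one element. This does not affect the degree. Apply the result for sentences, and replace each atom $P_i(y)$ by $y=x_i$. Item (ii) follows from (i) and Theorem~\ref{thm:FSV}. Item (iii) follows from (i) and Seese's theorem~\cite{Seese} that each FO sentence can be evaluated in linear time on structures of bounded degree.
\end{proof}

\section{An order-invariant sentence which is not Hanf-local}\label{sec:hanf}

The notation of Sections~\ref{sec:colors}--\ref{sec:orders} is no longer in force.

\subsection{Signings and good bases}
Let $\Gamma$ consist of three binary symbols $H$, $V$ and $\mathsf{In}$. A \emph{base} is a $\Gamma$-structure in which $H$ and $V$ are symmetric. The pairs in $H\cup V$ are its \emph{grid edges}, and the elements with an $H$-neighbor are its \emph{cells}. We write $\langle z\rangle=\{u:\mathsf{In}(u,z)\}$.

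A \emph{signing} is a symmetric relation $\omega\subseteq H\cup V$. A walk is \emph{even} if an even number of its steps belong to $\omega$. The signing is \emph{flat} if all closed walks of length $4$ along grid edges are even. For a set $Y$, let $\delta Y$ consist of the grid edges with exactly one end in $Y$. The signing is \emph{trivial} if $\omega=\delta Y$ for some $Y$. Replacing $\omega$ by $\omega\mathbin{\triangle}\delta Y$ affects neither flatness nor triviality.

Now let the base be ordered, and let $c$ be an element. The \emph{gap} of $u\in\langle c\rangle$ is the set of all $v\ge u$ such that no $w\in\langle c\rangle$ satisfies $u<w\le v$. The \emph{trace} of a cell $x$ is
\[\tr_c(x)=\{u\in\langle c\rangle:\text{the gap of $u$ meets }\langle x\rangle\}.\]
For a second element $F$, put
\[Z(c,F)=\{x\text{ a cell}:\tr_c(x)=\langle s\rangle\text{ for some }s\in\langle F\rangle\}.\]
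This set is defined by a fixed FO formula with parameters $c,F$. So there is an FO sentence $\alpha$ over $\Gamma\cup\{<,\omega\}$ stating:
\begin{quote}
There are $c,F,F'$ such that $Z(c,F)$ is non-empty and closed under taking $H$-neighbors, and $\omega$ agrees with $\delta Z(c,F')$ on the $H$-edges inside $Z(c,F)$.
\end{quote}
A base is \emph{good} if, for every order and every flat signing $\omega$, the sentence $\alpha$ holds if and only if $\omega$ is trivial.

\subsection{Good bases with a locally trivial signing}

\begin{lemma}\label{lem:base}
For every $g\ge4$ there is a good base $\str S$ with a flat, non-trivial signing under which every closed walk of length at most $g$ in the Gaifman graph of $\str S$ is even.
\end{lemma}
\begin{proof}
Put $\ell=g+1$. For a large integer $k$, let
\[n=\ell(2k+1)2^{\lfloor\sqrt k\rfloor},\qquad h=\frac n{2k+1},\qquad m=\frac n\ell .\]
Asymptotic notation refers to $k\to\infty$ with $g$ fixed. Note that $\log n=\Theta(\sqrt k)$.

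We build a random graph $D$ on $n$ \emph{cells}, $n$ \emph{points} and $n$ \emph{rulers}. The cells form the cylindrical grid $\mathbb Z_\ell\times[m]$. Its horizontal edges join $(i,j)$ to $(i+1,j)$, and its vertical edges join $(i,j)$ to $(i,j+1)$. A \emph{row} is a horizontal cycle $\mathbb Z_\ell\times\{j\}$. Each cell is joined to each point with probability $1/h$, and each ruler to each point with probability $k/h$, all independently. Given an order on the points and a set $C$ of points, we define the trace of a cell on $C$ as above, using the points joined to that cell.

\begin{claim}\label{cl:names}
With probability $1-e^{-\Omega(kn)}$, the following holds for every order on the points. There are a set $C$ of neighbors of one ruler, and a row, such that no cell of this row shares its trace on $C$ with another cell of the grid.
\end{claim}
\begin{proof}
Fix an order, and cut it into consecutive blocks $I_1,\ldots,I_{2k+1}$ of $h$ points. A given ruler has no neighbor in some block with probability at most $(2k+1)e^{-k}$. So with probability $1-e^{-\Omega(kn)}$ some ruler has a neighbor in every block. Condition on the edges at the rulers, assuming that this happens. Let $C$ consist of one neighbor of this ruler from each of $I_1,I_3,\ldots,I_{2k+1}$.

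Each of the first $k$ gaps of $C$ contains between $h$ and $3h$ points. A given cell misses these gaps independently, each with probability between $1/64$ and $1/2$. Hence its trace takes any given value with probability at most $(63/64)^k$.

Reveal the cells one by one. Whatever happened before, a cell repeats an earlier trace with probability at most $n(63/64)^k=e^{-\Omega(k)}$. If every row has a cell with a shared trace, then at least $m/2$ cells repeat an earlier trace. This has probability at most $2^ne^{-\Omega(km)}=e^{-\Omega(kn)}$. We conclude by a union bound over the $n!=e^{O(n\sqrt k)}$ orders.
\end{proof}

\begin{claim}\label{cl:girth}
With probability at least $e^{-k^{O(1)}}$, every cycle of $D$ of length at most $g$ consists of cells.
\end{claim}
\begin{proof}
Any other cycle of length at most $g$ contains $j$ points, for some $j\in[g]$. Between consecutive points it has either one ruler or a path of cells. So there are at most $(5^gn^2)^j$ potential cycles with $j$ points. Each uses $2j$ random edges, and is present with probability at most $(k/h)^{2j}\le1/2$. The sum of all these probabilities is at most
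\[\mu=\sum_{j=1}^g\bigl(5^gk^2(2k+1)^2\bigr)^j=k^{O(1)}.\]
By Harris's inequality and the bound $1-x\ge e^{-2x}$ for $0\le x\le1/2$, none of these cycles is present with probability at least $e^{-2\mu}$.
\end{proof}

As $n$ grows faster than every power of $k$, for large $k$ some graph $D$ has both properties. Fix it. The domain of $\str S$ consists of the cells, the points, and the following new elements for each ruler: one for each set of its neighbors, and one for each family of such sets. The relations $H$ and $V$ are the horizontal and vertical edges. The relation $\mathsf{In}$ relates each point to the cells joined to it, and also expresses membership of points in sets and of sets in families.

We check that $\str S$ is good. Fix an order, take $C$ and a row $X$ from Claim~\ref{cl:names}, and let $c$ represent $C$. For any $Y\subseteq X$, the family $\{\tr_c(x):x\in Y\}$ is represented by an element $F$, and then $Z(c,F)=Y$. If $\omega=\delta Y_0$ is trivial, the sets $X$ and $X\cap Y_0$ therefore witness $\alpha$. Conversely, let $\omega$ be flat and let $\alpha$ hold. The first set witnessing $\alpha$ contains a whole row, and that row is even. Over $\mathbb F_2$, the cycle space of the cylindrical grid is generated by its squares and any one row. So all its cycles are even, and $\omega$ is trivial.

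Finally, let $\omega$ consist of the horizontal edges between columns $\ell-1$ and $0$. Every row is odd, so $\omega$ is not trivial. A cycle of the grid of length less than $\ell$ does not wind around the cylinder, so it is even. Consider a closed walk of length at most $g$ in $\str S$. Replacing each new element by its ruler and omitting stationary steps gives a closed walk in $D$ with the same steps in $\omega$. The edges it uses an odd number of times decompose into cycles of length at most $g$. These lie in the grid by Claim~\ref{cl:girth}, so the walk is even. In particular $\omega$ is flat, as $g\ge4$.
\end{proof}

\subsection{Certifying that a base is good}
Let $\Sigma$ extend $\Gamma$ by a unary symbol $T$, binary symbols $\mathsf{Next}$, $\mathsf{Over}$, $\mathsf{Link}$, and a ternary symbol $\mathsf{Rel}$. Let $P$ be the set of elements of $T$ with no $\mathsf{Next}$-predecessor, and $Q$ the set of those with no $\mathsf{Next}$-successor. Let $\psi$ be the conjunction of the following conditions.
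\begin{enumerate}[label=(A\arabic*)]
\item $\mathsf{Next}$ is the graph of a partial injection from $T$ to $T$, the set $P$ is non-empty, and $H,V,\mathsf{Link}$ are symmetric.
\item For each $E\in\Gamma$: if $E(x,y)$, then $x,y\in T$, $x\in P\Leftrightarrow y\in P$, and $x\in Q\Leftrightarrow y\in Q$. Moreover, if $\mathsf{Next}(x,x')$ and $\mathsf{Next}(y,y')$, then $E(x,y)\Leftrightarrow E(x',y')$.
\item The family of relations $\{(x,y)\in Q^2:\mathsf{Rel}(z,x,y)\}$, for all elements $z$, contains the empty relation and is closed under adding a pair from $Q^2$.
\item The base induced on $Q$ is good.
\item Each $x\in P$ has exactly two \emph{sheets}, that is, elements $s$ with $\mathsf{Over}(s,x)$. For each grid edge $(x,y)$ inside $P$, the relation $\mathsf{Link}$ induces a bijection from the sheets of $x$ to those of $y$.
\end{enumerate}
Only (A4) is not visibly first-order. Goodness is a second-order property whose quantifiers range over unary and binary relations. In a finite structure satisfying (A3), every binary relation on $Q$ is represented by an element, and these quantifiers can be replaced by first-order ones. So we may take $\psi$ to be an FO sentence over $\Sigma$.

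In an ordered model of $\psi$, define a signing $\omega_<$ of the base on $P$: it contains a grid edge $(x,y)$ if the smaller sheet of $x$ is linked to the larger sheet of $y$. This relation is FO-definable, and it is symmetric by (A1) and (A5). Let
\[\varphi\ :=\ \psi\ \wedge\ \text{``$\omega_<$ is flat''}\ \wedge\ \text{``$\alpha$ holds on $P$ for the signing $\omega_<$''}.\]

\begin{lemma}\label{lem:invariant}
A finite ordered model of $\psi$ satisfies $\varphi$ if and only if $\omega_<$ is flat and trivial. The sentence $\varphi$ is order-invariant.
\end{lemma}
\begin{proof}
By (A1) and finiteness, following $\mathsf{Next}$ as long as possible defines a bijection from $P$ to $Q$. By (A2), two related elements of $P$ stay related along the way and reach $Q$ at the same step. The same holds backwards from $Q$. So this bijection is an isomorphism of bases, and the base on $P$ is good by (A4). This proves the first statement.

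If $\psi$ fails, then $\varphi$ fails under every order. Otherwise consider two orders $<$ and $<'$, and let $Y$ be the set of elements of $P$ whose sheets they compare differently. Then $\omega_{<'}=\omega_<\mathbin{\triangle}\delta Y$. So the two signings agree on flatness and on triviality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hanf}}

\begin{proof}
We may assume $r\ge2$. Take $\str S$ and its signing $\omega$ from Lemma~\ref{lem:base} with $g=2r+1$. We treat $\omega$ as a function with values in $\mathbb F_2$. For $i\in\{0,1\}$, the structure $\str A_i$ consists of:
\begin{itemize}
\item copies of $\str S$, called \emph{layers} $0,\ldots,2r$, whose union is $T$, with $\mathsf{Next}$ mapping each layer identically onto the following one;
\item one element for each binary relation on layer $2r$, representing it through $\mathsf{Rel}$;
\item two sheets $x^0,x^1$ for each $x$ in layer $0$, where $x^\epsilon$ is linked to $y^{\epsilon+i\cdot\omega(x,y)}$ for each grid edge $(x,y)$ and $\epsilon\in\mathbb F_2$.
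\end{itemize}
Both structures satisfy $\psi$. Under an order with $x^0<x^1$ for all $x$, the signing $\omega_<$ is empty in $\str A_0$ and equals $\omega$ in $\str A_1$. By Lemma~\ref{lem:invariant}, $\str A_0\models\varphi$ and $\str A_1\not\models\varphi$.

The two structures differ only in the links between sheets. So the distance from an element $v$ to the set of sheets is the same in both. If it exceeds $r$, then the two $r$-balls around $v$ are identical.

Otherwise both balls lie in the set $U$ formed by the sheets and the layers $0,\ldots,2r-1$. The natural projection $\pi\colon U\to S$ sends adjacent elements to equal or adjacent ones. Hence both balls lie in $\pi^{-1}(N)$, where $N$ is the $r$-ball around $\pi(v)$ in $\str S$.

For $x\in N$, let $\beta(x)\in\mathbb F_2$ be the parity of the number of steps in $\omega$ on a fixed shortest path from $\pi(v)$ to $x$. A grid edge $(x,y)$ inside $N$ forms, with the paths to $x$ and $y$, a closed walk of length at most $2r+1$. This walk is even, so $\omega(x,y)=\beta(x)+\beta(y)$. Therefore the map which sends $x^\epsilon$ to $x^{\epsilon+\beta(x)}$ and fixes the layers is an isomorphism from $\str A_0[\pi^{-1}(N)]$ to $\str A_1[\pi^{-1}(N)]$. It fixes $v$, since $\beta(\pi(v))=0$. Thus $v$ has the same $r$-type in both structures.
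\end{proof}

\section{A nowhere dense class without the collapse}\label{sec:nd}

A class is \emph{nowhere dense} if for every $r$ there is $t$ such that none of its Gaifman graphs contains the $r$-subdivision of $K_t$ as a subgraph. In particular, a sequence of finite graphs whose girth tends to infinity forms a nowhere dense class.

\begin{proof}[Proof of Proposition~\ref{prop:nd}]
We use bipartite graphs whose sides, \emph{items} and \emph{points}, are marked, and whose edges are red or blue. Let $\theta$ say that for some item the edge colors, read along the order of its neighbors, form a word in $(\text{red}\ \text{blue})^+$.

Fix $g\ge2$. Take a $2g$-uniform hypergraph with $n$ points and at least $n^{1+\varepsilon}$ hyperedges whose incidence graph $G$ has girth greater than $g$. The hyperedges are the items. Independently at each item, color a uniformly random half of the edges red and the rest blue. For a fixed order on the points, $\theta$ fails with probability at most $(1-4^{-g})^{n^{1+\varepsilon}}$. This is less than $1/n!$ for large $n$. So we can color $G$ so that $\theta$ holds under every order.

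We form two multigraphs. The first is $G$ together with, for each point, a new item joined to it by $g$ red and $g$ blue new edges. The second has one item and one point, joined by $g$ red and $g+1$ blue new edges. For each of them, choose a finite group $\Lambda$ with an element $s_e$ for each new edge $e$, such that no non-empty reduced word of length at most $g$ in these elements equals $1$. It exists because free groups are residually finite. Put $s_e=1$ for the edges of $G$. Replace each vertex $x$ by $\{x\}\times\Lambda$, and each edge $e$ from an item $x$ to a point $y$ by the edges from $(x,\lambda)$ to $(y,\lambda s_e)$, of the same color. Call the results $\str A_g$ and $\str B_g$.

Both have girth greater than $g$. Indeed, a cycle of length at most $g$ projects to a closed walk without backtracking, whose word in the new edges freely reduces to the empty word. Such a walk either lies in $G$, or contains a non-empty closed walk in $G$ between two cancelling letters. Both cases contradict the girth of $G$.

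The graph $\str A_g$ contains a copy of $G$ whose items have no further neighbors, so it satisfies $\theta$ under every order. In $\str B_g$ every item has odd degree, so $\theta$ fails under every order. Thus $\theta$ is order-invariant on the nowhere dense class $\CC=\{\str A_g,\str B_g:g\ge2\}$.

Let $\mathcal T$ be the theory of non-empty forests of this kind in which every vertex has infinitely many red and infinitely many blue edges. Its countable models are the disjoint unions of copies of one infinite tree. In this tree, the balls around a vertex are determined by its side, and both sides have vertices arbitrarily far apart. By Gaifman's locality theorem (see~\cite{Libkin}) all these models are elementarily equivalent, so $\mathcal T$ is complete. Each finite set of its axioms holds in $\str A_g$ and $\str B_g$ for large $g$. By compactness, every FO sentence without the order has the same truth value in $\str A_g$ and $\str B_g$ for large $g$. So none is equivalent to $\theta$ on $\CC$.
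\end{proof}

\end{document}
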